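\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\dvr}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}

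\begin{document}
\title{Structure of Abbes-Saito spaces and the formulas of
Hilbert and Herbrand for imperfect residue fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the connected components of the affinoid spaces defining the two
ramification filtrations of Abbes and Saito are polydiscs, and that their
reductions give isogenies of vector groups. This holds for every finite Galois
extension of a complete discrete valuation field, of equal or mixed
characteristic, at every level in the wild range.

We deduce a description of the logarithmic filtration which uses only the action
of the Galois group on the field. We also extend Hilbert's formula for the
different, and Herbrand's relation between the upper and lower numberings, to
arbitrary residue fields.
\end{abstract}

\section*{Introduction}

Let $K$ be a complete discrete valuation field whose residue field $F_{K}$ has
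characteristic $p>0$, and let $L$ be a finite Galois extension of $K$ with group
$G$ and ramification index $e$. If $F_{K}$ is perfect, the upper ramification
groups are obtained from the valuations of the elements $\sigma(c)/c-1$ by
Herbrand's change of variable, and they determine the different by Hilbert's
formula (\cite[Chapitre IV]{se}). Both facts rest on the existence of a single
generator of $\dvr_{L}$ over $\dvr_{K}$.

For an arbitrary $F_{K}$, Abbes and Saito (\cite{as1}) defined a non-logarithmic
filtration $\{G^{r}\}$ and a logarithmic filtration $\{G^{r}_{\log}\}$ by means of
the connected components of certain affinoid spaces. When $G$ is abelian and $K$
has characteristic $p$, these filtrations agree with those of Matsuda and Kato
(\cite{ma}, \cite{ka}), by the work of Abbes-Saito (\cite{as3}) and Yatagawa
(\cite{ya}). They can then be computed with Witt vectors. The formulas of Herbrand
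and Hilbert, however, break down when the residue extension is inseparable (see
\cite[Section 4]{xz}), and even for abelian $G$ the filtrations do not determine
the different. In this paper, we determine the structure of the spaces of Abbes
and Saito, and we find in them the invariants which restore both formulas.

Let $C$ be the completion of an algebraic closure of $K$, with valuation ring
$\dvr$, maximal ideal $\fm$ and residue field $k$. The valuation $v$ is normalized
by $v(\pi)=1$ for a uniformizer $\pi$ of $K$. Take generators
$x=(x_{1},\ldots,x_{n})$ of $\dvr_{L}$ over $\dvr_{K}$ such that $x_{1}$ is a
uniformizer. The non-logarithmic space of level $r$ is the part of the closed unit
polydisc $D^{n}$ over $C$ where all the relations of $x$ have valuation at least
$r$. The logarithmic space is defined by one more inequality. Near $x$, either
space is cut out by $n$ inequalities $v(f_{j})\ge \lambda_{j}$
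(Subsection \ref{ssspace}).

\begin{thm}
\label{thmpoly}
Let $r>1$ be a rational number and $Y$ the connected component containing $x$ of
the non-logarithmic space of level $r$.
\begin{enumerate}
\item $Y$ is isomorphic to $D^{n}$.
\item The reduction $\bar{Y}$ has a structure of vector group such that the
morphism $\bar{Y}\rightarrow \Ga^{n}$ defined by the functions
$f_{j}/\pi^{\lambda_{j}}$ is an isogeny. The kernel is isomorphic to
\[
G^{r}/G^{r+}\times \alpha_{q_{1}}\times\cdots\times\alpha_{q_{n}},
\]
where $q_{1},\ldots,q_{n}$ are powers of $p$ with $q_{1}\cdots q_{n}=|G^{r+}|$.
\end{enumerate}
The same holds for the logarithmic space and $G^{r}_{\log}$, for every rational
number $r>0$.
\end{thm}

The infinitesimal part of the kernel is the new invariant. In the logarithmic
case, both this invariant and the filtration can be defined without rigid
geometry. Let $A_{0}$ be the $\dvr$-subalgebra of $\Map(G,C)$ generated by the
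functions $\sigma\mapsto\sigma(c)/c$ for $c\in L^{\times}$. For an
$\dvr$-subalgebra $A$ of $\Map(G,C)$ and a rational number $\eps>0$, we put
\[
R_{\eps}(A)=A\bigl[\,h\in\Map(G,C)\ \big|\ h^{q}\in A \text{ and }
\pi^{\eps/q}h\in A \text{ for some power $q$ of $p$}\,\bigr].
\]

\begin{thm}
\label{thmorder}
The algebra $A_{0}$ extends to a unique piecewise linear family
$\{A_{r}\}_{r\in\BQ_{\ge 0}}$ of subalgebras of $\Map(G,\dvr)$ (Definition
\ref{defpl}) such that, for each $r$, we have $A_{r+\eps}=R_{\eps}(A_{r})$ for
all sufficiently small $\eps>0$. This family has the following properties:
\begin{enumerate}
\item $G^{r+}_{\log}=\{\sigma\in G\mid h(\sigma)\equiv h(1) \bmod \fm
\text{ for every } h\in A_{r}\}$.
\item The local ring of $A_{r}\otimes_{\dvr}k$ at $1\in G$ is isomorphic to
$k[T_{1},\ldots,T_{n}]/(T_{1}^{q_{1}(r)},\ldots,T_{n}^{q_{n}(r)})$ for powers
$q_{1}(r)\ge\cdots\ge q_{n}(r)\ge 1$ of $p$. For $r>0$, these are the integers in
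the logarithmic case of Theorem \ref{thmpoly}.
\end{enumerate}
\end{thm}

Thus the integers $q_{i}(r)$ greater than $1$ depend only on $L/K$ and $r$. The
$q_{i}$ are step functions of $r$, equal to $1$ for large $r$.

\begin{thm}
\label{thmhh}
\begin{enumerate}
\item The different $\mathfrak{D}_{L/K}$ satisfies
\[
v(\mathfrak{D}_{L/K})=1-\frac{1}{e}
+\int_{0}^{\infty}\sum_{i=1}^{n}\Bigl(1-\frac{1}{q_{i}(r)}\Bigr)dr.
\]
\item Let $\sigma\neq 1$ be an element of the wild inertia group and $r(\sigma)$
the largest $r$ such that $\sigma\in G^{r}_{\log}$. Then
\[
\min_{c\in L^{\times}}v\Bigl(\frac{\sigma(c)}{c}-1\Bigr)
=\int_{0}^{r(\sigma)}\frac{dr}{q_{\sigma}(r)},
\]
where $q_{\sigma}$ is a step function, defined by (\ref{eqqsigma}), whose value
at $r$ is one of the integers $q_{i}(r)>1$.
\end{enumerate}
\end{thm}

If $F_{K}$ is perfect, then $q_{1}(r)=|G^{r+}_{\log}|$ and the other $q_{i}(r)$
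are $1$, so that Theorem \ref{thmhh} consists of the formulas of Hilbert and
Herbrand. In general, the order of the ramification group is replaced by a
canonical factorization of it. This factorization can change at values of $r$
where the group does not (Example \ref{exhidden}).

For a single generator, the components are discs for elementary reasons. The
classical formulas for monogenic extensions are studied by Spriano (\cite{sp}),
and de Smit (\cite{ds}) gives a version of Hilbert's formula for the lower
numbering with a correction term measuring the failure of monogenicity. For
abelian extensions of higher local fields, Hyodo (\cite{hy}) bounds the different
from above and below by the upper jumps. Theorem \ref{thmhh} (i) is an exact
formula behind inequalities of this shape (Corollary \ref{corineq}). The case
$G^{r+}=1$ of Theorem \ref{thmpoly} (ii), where the isogeny is \'{e}tale, is due
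to Saito (\cite{sa2}), after earlier cases in \cite{as2} and \cite{sa1}. We do not
use this case. Hence we obtain another proof of his theorem that $G^{r}/G^{r+}$ is
an $\mathbf{F}_{p}$-vector space.

The proof follows the component as the level increases from $0$. It starts from
the theorem of Pickert and Rasala on purely inseparable field extensions, and then
alternates two steps. If the component is a polydisc, we twist a polynomial
parametrization of it by homomorphisms of truncated valuation rings and find that
every translation of $\Ga^{n}$ lifts to $\bar{Y}$. This gives the group structure.
If the reduction is an isogeny, it has weighted homogeneous initial terms, and the
components at the following levels are weighted subdiscs. The idea of deducing a
group structure from the lifting of translations is Saito's (\cite{sa2}), and the
use of truncated valuation rings in ramification theory goes back to Krasner and
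Deligne (see \cite{de}).

There are three sections. Section \ref{secpoly} prepares lemmas on polynomial maps
over $k$ and over $\dvr$. In Section \ref{secas}, we recall the spaces of Abbes
and Saito and prove Theorem \ref{thmpoly}. Theorems \ref{thmorder} and \ref{thmhh}
are proved in Section \ref{sechh}.

\tableofcontents

\section{Polynomial maps and weights}
\label{secpoly}

We fix an algebraic closure $\bar{K}\subset C$ of $K$ and a compatible system of
powers $\pi^{r}\in\bar{K}$ for $r\in\BQ$. We write $T=(T_{1},\ldots,T_{n})$, and
$\pi^{\omega}T=(\pi^{\omega_{1}}T_{1},\ldots,\pi^{\omega_{n}}T_{n})$ for
$\omega\in\BQ^{n}$. A bar over an element or a polynomial denotes its reduction
modulo $\fm$. The open unit polydisc is denoted by $D^{n}_{-}\subset D^{n}$.

\subsection{Isogenies of vector groups}
\label{ssisog}

We begin with a criterion for a finite morphism to be an isogeny. For \'{e}tale
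coverings, a criterion of this kind is used in \cite{sa2}.

\begin{lem}
\label{lemgroup}
Let $\Phi\colon\BA^{n}_{k}\rightarrow\BA^{n}_{k}$ be a finite morphism with
$\Phi(0)=0$. Assume that for every $c\in k^{n}$ there is a morphism
$\tau\colon\BA^{n}_{k}\rightarrow\BA^{n}_{k}$ such that $\Phi\circ\tau=\Phi+c$.
Then there is an automorphism $\alpha$ of $\BA^{n}_{k}$ fixing $0$ such that
$\Phi\circ\alpha$ is an isogeny $\Ga^{n}\rightarrow\Ga^{n}$.
\end{lem}

\begin{proof}
A morphism $\tau$ for which $\Phi\circ\tau-\Phi$ is constant is finite of degree
$1$, hence an automorphism. Let $\Gamma$ be the group of all such $\tau$. Each
$T_{i}$ satisfies a monic equation with coefficients $g_{l}(\Phi)\in k[\Phi]$, and
$\tau^{*}T_{i}$ satisfies the monic equation with coefficients $g_{l}(\Phi+c)$.
Hence the degree of $\tau^{*}T_{i}$ is bounded independently of $\tau$. The span
$E$ of $1$, the $\Phi_{j}$ and all the $\tau^{*}T_{i}$ is therefore a
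finite-dimensional $\Gamma$-stable subspace generating $k[T]$. An element $g$ of
$\mathrm{GL}(E)$ comes from $\Gamma$ if and only if it preserves the kernel of
$\Sym E\rightarrow k[T]$ and $g\Phi_{j}-\Phi_{j}\in k$ for every $j$. These are
closed conditions. Thus $\Gamma$, with the reduced structure, is a smooth affine
algebraic group acting on $\BA^{n}_{k}$.

The homomorphism $\Gamma\rightarrow\Ga^{n}$ sending $\tau$ to
$\Phi\circ\tau-\Phi$ is surjective. Its kernel is finite, since its $k$-points are
automorphisms of the finite extension $k(T)/k(\Phi)$. On the identity component
$\Gamma^{0}$, the commutator map and the $p$-th power map take values in this
kernel, so that they are trivial. Every orbit of $\Gamma^{0}$ is mapped onto
$\BA^{n}_{k}$ by $\Phi$ and is therefore open. Hence the action is transitive, and
$\BA^{n}_{k}$ is identified with the quotient of $\Gamma^{0}$ by the
scheme-theoretic stabilizer of $0$. Under this identification $\Phi$ is a
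homomorphism. The quotient is a smooth connected commutative affine group killed
by $p$, so it is isomorphic to $\Ga^{n}$ (\cite[Chapitre VII, no.~11]{se2}).
\end{proof}

For $\omega\in\BQ_{>0}^{n}$, the \textit{weight} of a monomial $T^{m}$ is
$\omega\cdot m$. We write $\ord_{\omega}$ for the least weight occurring in a
power series and $\deg_{\omega}$ for the greatest weight occurring in a
polynomial. Let $\nu_{\omega}(\theta)$ be the number of monomials of weight less
than $\theta$. For a ring $A$, let $U_{\omega}(A)$ be the group of substitutions
$\beta$ of the form
\begin{equation}
\label{equ}
\beta_{i}(T)=T_{i}+\sum_{0<\omega\cdot m<\omega_{i}}b_{i,m}T^{m},
\qquad b_{i,m}\in A.
\end{equation}

\begin{defn}
\label{defadapt}
Let $\omega,w\in\BQ_{>0}^{n}$. We say that
$\Phi=(\Phi_{1},\ldots,\Phi_{n})\in k[[T]]^{n}$ is
\textit{$(\omega,w)$-adapted} if $\ord_{\omega}\Phi_{j}\ge w_{j}$ for every $j$
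and if the parts $H_{j}$ of $\Phi_{j}$ of weight $w_{j}$ have no common zero in
$k^{n}$ other than $0$. We call $H=(H_{1},\ldots,H_{n})$ the \textit{initial part}
of $\Phi$. A tuple whose $j$-th component is purely of weight $w_{j}$ for every
$j$ is called \textit{homogeneous}.
\end{defn}

For an adapted $\Phi$, the $H_{j}$ form a regular sequence and are algebraically
independent. By passing to the associated graded rings, we see that
$k[[T]]/(\Phi)$ has dimension $\prod_{j}w_{j}/\prod_{i}\omega_{i}$. Similarly, any
tuple obtained by adding terms of weight less than $w_{j}$ to $H_{j}$ defines a
finite morphism $\BA^{n}_{k}\rightarrow\BA^{n}_{k}$ whose degree is this number.

\begin{lem}
\label{lemadapt}
Let $\Phi\colon\Ga^{n}\rightarrow\Ga^{n}$ be an isogeny and $q$ the order of the
identity component $N^{0}$ of its kernel. Let $w\in\BQ_{>0}^{n}$.
\begin{enumerate}
\item There are additive power series $z_{1},\ldots,z_{n}$ with $k[[z]]=k[[T]]$
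and $\omega\in\BQ_{>0}^{n}$ such that $\Phi$ is $(\omega,w)$-adapted in the
coordinates $z$. Each $\omega_{i}$ belongs to $\bigcup_{j}p^{\BZ}w_{j}$ and
satisfies $q^{-1}\min_{j}w_{j}\le\omega_{i}\le\max_{j}w_{j}$.
\item If $w=(1,\ldots,1)$, then the numbers $q_{i}=1/\omega_{i}$ are powers of
$p$, we have $(\Phi)=(z_{1}^{q_{1}},\ldots,z_{n}^{q_{n}})$ in $k[[T]]$, and
$N^{0}\simeq\prod_{i}\alpha_{q_{i}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $N^{0}$ is killed by the $q$-th power Frobenius, and
$\Ga^{n}/N^{0}$ is \'{e}tale over the target of $\Phi$. Hence every non-zero
$h\in k[[T]]$ satisfies $h^{q}=g(\Phi)$ for a unique
$g\in k[[V_{1},\ldots,V_{n}]]$, and $g$ is additive if $h$ is. We give $V_{j}$ the
weight $w_{j}$. We put $\wt(h)=q^{-1}\ord_{w}g$, and we let
$\ini(h)\in k[V^{1/q}]$ be the $q$-th root of the part of $g$ of least weight.

Let $\mathcal{M}$ be the $k$-span of the $\ini(h)$ for additive $h$. It is a
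graded subspace of the space of additive polynomials in $V^{1/q}$, and it is
stable under the $p$-th power map $\varphi$. It contains $V_{j}=\ini(\Phi_{j})$,
so it has finite codimension. Since $\varphi$ is injective and $k$ is perfect, it
follows that $\mathcal{M}/\varphi\mathcal{M}$ has dimension $n$. Take additive
series $z_{1},\ldots,z_{n}$ such that the $\ini(z_{i})$ give a basis of this
quotient, and put $\omega_{i}=\wt(z_{i})$. By induction on the weight, the
elements $\ini(z_{i})^{p^{l}}$ span $\mathcal{M}$. By successive approximation,
every additive series $h$ is then of the form
\begin{equation}
\label{eqexp}
h=\sum_{p^{l}\omega_{i}\ge\wt(h)}c_{i,l}\,z_{i}^{p^{l}},\qquad c_{i,l}\in k.
\end{equation}
Taking $h=T_{i}$, we see that $k[[z]]=k[[T]]$. Taking $h=\Phi_{j}$, we see that
$\ord_{\omega}\Phi_{j}\ge w_{j}$ in the coordinates $z$, and that the part $H_{j}$
of weight $w_{j}$ satisfies $H_{j}(\ini(z))=V_{j}$. Hence the $\ini(z_{i})$ are
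algebraically independent. Their $q$-th powers are polynomials without constant
term in the $H_{j}(\ini(z))$, so that $H$ has no zero other than $0$. Finally,
$\omega_{i}$ is the weight of some $V_{j}^{p^{l}/q}$ with $l\ge 0$, and
$\omega_{i}\le\max_{j}w_{j}$ because $z_{i}$ must occur in $H$.

(ii) By (i), the $q_{i}$ are powers of $p$. By (\ref{eqexp}), we have
$\Phi_{j}=\sum_{i}a_{ji}z_{i}^{q_{i}}$ with $a_{ji}\in k[[z]]$. The matrix
$(a_{ji}(0))$ is invertible since $H$ has no zero other than $0$. This gives the
equality of ideals. The last assertion follows since the $z_{i}$ are additive.
\end{proof}

The next lemma will show that our construction ends after finitely many steps.

\begin{lem}
\label{lemopp}
Let $H$ be homogeneous and $(\omega,w)$-adapted, and let $\Phi$ be obtained by
adding terms of positive weight less than $w_{j}$ to $H_{j}$. Assume that
$k[T]^{q}\subset k[\Phi]$ for a power $q$ of $p$, and that $\Phi$ is
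$(\omega',w)$-adapted in some formal coordinates $z$ at the origin. Then
$\nu_{\omega'}(\theta)\ge\nu_{\omega}(\theta)$ for every $\theta$. If
$\nu_{\omega'}=\nu_{\omega}$, then $\Phi\circ\beta$ is homogeneous for some
$\beta\in U_{\omega}(k)$.
\end{lem}

\begin{proof}
We compute $\deg_{\omega}$ in the coordinates $T$ and $\ord_{\omega'}$ in the
coordinates $z$. Let $h\in k[T]$ be non-zero and write $h^{q}=g(\Phi)$. The parts
of the $\Phi_{j}$ of greatest weight in $T$ are algebraically independent, and so
are their parts of least weight in $z$. Hence
\begin{equation}
\label{eqopp}
q\ord_{\omega'}h=\ord_{w}g\le\deg_{w}g=q\deg_{\omega}h.
\end{equation}
The space of polynomials with $\deg_{\omega}<\theta$ therefore injects into the
quotient of $k[[z]]$ by the series with $\ord_{\omega'}\ge\theta$. The dimensions
of these two spaces are $\nu_{\omega}(\theta)$ and $\nu_{\omega'}(\theta)$.

Suppose that these injections are bijective. Taking $\theta=\omega_{i}$, we find a
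polynomial $h_{i}$ with $\deg_{\omega}h_{i}<\omega_{i}$ such that
$T'_{i}=T_{i}-h_{i}$ satisfies $\ord_{\omega'}T'_{i}\ge\omega_{i}$. In particular
$h_{i}(0)=0$, and $T'\in U_{\omega}(k)$. Equality holds in (\ref{eqopp}) for
$h=T'_{i}$. Hence $T'_{i}$ is purely of weight $\omega_{i}$ in the graded ring
$k[\Phi^{1/q}]$, where $\Phi_{j}$ has weight $w_{j}$. Since the $T'_{i}$ are
algebraically independent, the polynomial expressing $\Phi_{j}$ in terms of $T'$
is purely of weight $w_{j}$. The inverse of $T'$ is the required $\beta$.
\end{proof}

\subsection{Weighted subdiscs}
\label{sssubdisc}

Let $P=(P_{1},\ldots,P_{n})\in\dvr[T]^{n}$ satisfy $P(0)=0$, and assume that
$\bar{P}$ is $(\omega,w)$-adapted with initial part $H$. Writing
$P_{j}=\sum_{m}c_{j,m}T^{m}$, we put
\[
\eps(P)=\min_{\omega\cdot m<w_{j}}\frac{v(c_{j,m})}{w_{j}-\omega\cdot m}
\in\BQ_{>0}\cup\{\infty\},
\qquad
P^{[\eps]}(T)=\pi^{-\eps w}P(\pi^{\eps\omega}T).
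\]

\begin{lem}
\label{lemstep}
Let $\eps$ be a rational number such that $0<\eps\le\eps(P)$.
\begin{enumerate}
\item $P^{[\eps]}$ has coefficients in $\dvr$. Its reduction is obtained by adding
terms of positive weight less than $w_{j}$ to $H_{j}$, and it is equal to $H$ if
and only if $\eps<\eps(P)$.
\item For $t\in D^{n}_{-}(C)$, we have $v(P_{j}(t))\ge\eps w_{j}$ for every $j$ if
and only if $v(t_{i})\ge\eps\omega_{i}$ for every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The coefficient of $T^{m}$ in $P_{j}^{[\eps]}$ has valuation
$v(c_{j,m})+\eps(\omega\cdot m-w_{j})$.

(ii) The second condition implies the first by (i). Suppose that
$\eta=\min_{i}v(t_{i})/\omega_{i}$ is less than $\eps$. Then $\eta>0$, and
$t=\pi^{\eta\omega}t'$ with $t'\in\dvr^{n}$ and $\bar{t}'\neq 0$. By (i), the
reduction of $\pi^{-\eta w}P(t)$ is $H(\bar{t}')\neq 0$. Hence
$v(P_{j}(t))=\eta w_{j}<\eps w_{j}$ for some $j$.
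\end{proof}

We say that $P$ is \textit{optimal} if $\eps(P)=\infty$ or if no element of
$U_{\omega}(k)$ makes the reduction of $P^{[\eps(P)]}$ homogeneous.

\begin{lem}
\label{lemopt}
Assume that $P$ has coefficients in $\dvr_{\bar{K}}$. Then there is
$\beta\in U_{\omega}(\dvr_{\bar{K}})$ reducing to the identity such that
$P\circ\beta$ is optimal.
\end{lem}

\begin{proof}
We may assume that $\eps(P)$ is finite. Let $U'$ be the set of substitutions
(\ref{equ}) over $\bar{K}$ with
$v(b_{i,m})\ge\eps(P)(\omega_{i}-\omega\cdot m)$. It is a group, being a conjugate
of $U_{\omega}(\dvr_{\bar{K}})$, and its elements reduce to the identity. It is
also the set of $\bar{K}$-points of a closed polydisc over a finite extension of
$K$. Up to a positive constant factor, the function
$\beta\mapsto\eps(P\circ\beta)$ on $U'$ is $\min_{l}v(g_{l}(\beta))$, where the
$g_{l}$ are suitable powers of finitely many coefficients of $P\circ\beta$. Such a
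function attains its supremum. This is clear if the $g_{l}$ have a common zero.
Otherwise, we apply the maximum principle to $1/g_{l}$ on the rational subdomain
where $g_{l}$ has the least valuation.

Take $\beta\in U'$ attaining the supremum $\eps$, and put $P'=P\circ\beta$.
Suppose that $P'$ is not optimal. Then $\eps$ is finite, and there is
$\beta_{1}\in U_{\omega}(\dvr_{\bar{K}})$ such that
$(P')^{[\eps]}\circ\beta_{1}$ has homogeneous reduction. The substitution
$\beta_{2}(T)=\pi^{\eps\omega}\beta_{1}(\pi^{-\eps\omega}T)$ belongs to $U'$, since
$\eps\ge\eps(P)$. It satisfies
$(P'\circ\beta_{2})^{[\eps]}=(P')^{[\eps]}\circ\beta_{1}$. Hence
$\eps(P'\circ\beta_{2})>\eps$, which contradicts the choice of $\beta$.
\end{proof}

We close this section with a standard fact, in which no weights are involved.

\begin{lem}
\label{lemlocal}
Let $P\in\dvr[T]^{n}$ be such that $0$ is an isolated zero of $\bar{P}$. Let $Z$
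be the set of zeros of $P$ in $D^{n}_{-}(C)$, and assume that the Jacobian of $P$
vanishes at no point of $Z$. Then $Z$ is finite, and the $\dvr$-subalgebra
$B\subset\Map(Z,\dvr)$ generated by $T_{1},\ldots,T_{n}$ is local and free of rank
$|Z|$. It is the image of $\dvr[[T]]$, and $B\otimes_{\dvr}k=k[[T]]/(\bar{P})$.
\end{lem}

\begin{proof}
Consider the localization of $\dvr[T]/(P)$ at the origin of the closed fiber. It
is finite over the henselian ring $\dvr$ by Zariski's main theorem, and it is flat
since $\bar{P}$ is a regular sequence at $0$. Its generic fiber is \'{e}tale with
set of points $Z$. Hence it is equal to $B$. Being a lattice, $B$ is closed in
$\Map(Z,C)$, so that it contains the image of $\dvr[[T]]$.
\end{proof}

\section{Structure of Abbes-Saito spaces}
\label{secas}

\subsection{The spaces and their equations}
\label{ssspace}

We recall the constructions of \cite[Section 3]{as1}, in a form which covers the
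logarithmic and the non-logarithmic cases together.

Let $L\subset\bar{K}$ be a finite separable extension of $K$ with residue field
$F_{L}$ and ramification index $e$. Let $x=(x_{1},\ldots,x_{n})$ generate
$\dvr_{L}$ over $\dvr_{K}$, with $x_{1}$ a uniformizer, and let $I$ be the kernel
of $\dvr_{K}[X_{1},\ldots,X_{n}]\rightarrow\dvr_{L}$. Take $u\in\dvr_{K}[X]$
lifting the unit $u_{0}=x_{1}^{e}/\pi$, and put
\[
f_{1}=X_{1}^{e}/\pi-u.
\]

\begin{defn}
A \textit{level} is a pair $\lambda=(a,b)$ of rational numbers such that
$0<b\le a\le b+1$. We define an affinoid subdomain of $D^{n}$ over $C$ by
\[
X^{\lambda}=\{y\in D^{n}\mid v(h(y))\ge a \text{ for every } h\in I,\
v(f_{1}(y))\ge b\},
\]
and we let $Y^{\lambda}$ be its connected component containing $x$.
\end{defn}

We identify $\Sigma=\Hom_{K}(L,\bar{K})$ with a subset of $X^{\lambda}$ by
$\sigma\mapsto\sigma(x)$. Since $\pi f_{1}\in I$, the space $X^{(r,r-1)}$ is the
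non-logarithmic space of level $r>1$. The space $X^{(r,r)}$ is the logarithmic
space of level $r>0$ (\cite[Lemma 3.9]{as1}). If $L/K$ is Galois with group $G$,
the two filtrations are given by
\begin{equation}
\label{eqas}
G^{r}=\Sigma\cap Y^{(r,r-1)},\qquad G^{r}_{\log}=\Sigma\cap Y^{(r,r)}
\end{equation}
(\cite[Remarks 3.5 and 3.13]{as1}). They are trivial for large $r$. As usual,
$G^{r+}=\bigcup_{s>r}G^{s}$, and similarly for $G^{r+}_{\log}$.

Let $\fn=(X_{1})+I$ be the inverse image of the maximal ideal of $\dvr_{L}$. We
choose $f_{2},\ldots,f_{n}\in I$ whose images in
$\dvr_{K}[X]/(\pi,X_{1})=F_{K}[X_{2},\ldots,X_{n}]$ form a regular system of
parameters at $\fn$. Then $X_{1},\pi f_{1},f_{2},\ldots,f_{n}$ form a regular
system of parameters of $\dvr_{K}[X]_{\fn}$. The quotient by the last $n$ of them
is a discrete valuation ring which surjects onto $\dvr_{L}$. Hence
\begin{equation}
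\label{eqci}
I_{\fn}=(\pi f_{1},f_{2},\ldots,f_{n}).
\end{equation}
We put $f=(f_{1},\ldots,f_{n})$. Whenever a pair $\lambda=(a,b)$ is used as a
vector, it stands for $(\lambda_{1},\ldots,\lambda_{n})=(b,a,\ldots,a)$. We further
put
\[
\iota(T)=(x_{1}(1+T_{1}),\,x_{2}+T_{2},\ldots,x_{n}+T_{n}),\qquad
W=\iota(D^{n}_{-}).
\]
Polynomials outside $\fn$ take unit values on $W$. By (\ref{eqci}) and the
inequality $a\le b+1$, we have
\begin{equation}
\label{eqxw}
X^{\lambda}\cap W=\{y\in W\mid v(f_{j}(y))\ge\lambda_{j}\text{ for every }j\}.
\end{equation}
The zeros of $f$ in $W$ are the points of $\Sigma\cap W$. The Jacobian of $f$ does
not vanish at them, since $L/K$ is separable.

If the reduction of a power-bounded function on a connected affinoid over $C$
takes only finitely many values, then it is constant. Indeed, its fibers are
affinoid subdomains by the maximum principle. For $y\in X^{\lambda}(C)$, the
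reduction $\bar{y}$ is one of the finitely many $k$-points of $\dvr_{L}$ over
$\dvr_{K}$, and $(y_{1}/x_{1})^{e}\equiv u(y)/u_{0}\bmod\fm$. Hence
$Y^{\lambda}\subset W$.

We use the following theorem of Pickert and Rasala (\cite{pi}, \cite{ra}): if
$E/E_{0}$ is a finite purely inseparable extension and $\Omega\supset E_{0}$ is an
algebraically closed field, then
$E\otimes_{E_{0}}\Omega\simeq
\Omega[z_{1},\ldots,z_{m}]/(z_{1}^{q_{1}},\ldots,z_{m}^{q_{m}})$ for powers
$q_{i}$ of $p$. For an arbitrary finite extension $E/E_{0}$, the same description
holds for each local ring of $E\otimes_{E_{0}}\Omega$, as we see by replacing
$E_{0}$ by its separable closure in $E$.

\begin{lem}
\label{lemstart}
Let $\Phi$ be the reduction of $f\circ\iota\in\dvr_{L}[T]^{n}$. There are formal
coordinates $z$ and powers $q_{i}\ge 1$ of $p$ such that
$(\Phi)=(z_{1}^{q_{1}},\ldots,z_{n}^{q_{n}})$ in $k[[T]]$. In these coordinates,
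$\Phi$ is adapted for $\omega_{i}=1/q_{i}$ and $w=(1,\ldots,1)$.
\end{lem}

\begin{proof}
We have
\begin{align*}
\Phi_{1}&=\bar{u}_{0}(1+T_{1})^{e}
-\bar{u}(0,\bar{x}_{2}+T_{2},\ldots,\bar{x}_{n}+T_{n}),\\
\Phi_{j}&=\bar{f}_{j}(0,\bar{x}_{2}+T_{2},\ldots,\bar{x}_{n}+T_{n})
\qquad (j\ge 2).
\end{align*}
Hence $k[[T]]/(\Phi)$ is a local ring of
$\Lambda=(F_{L}\otimes_{F_{K}}k)[Z]/(Z^{e}-\bar{u}_{0}\otimes\bar{u}_{0}^{-1})$.
Let $t$ be an indeterminate and $\Omega$ an algebraic closure of $k(t)$. By
Eisenstein's criterion, $E=F_{L}(t)[Z]/(Z^{e}-t\bar{u}_{0})$ is a field. Rescaling
$Z$, we obtain $\Lambda\otimes_{k}\Omega\simeq E\otimes_{F_{K}(t)}\Omega$. Thus
$k[[T]]/(\Phi)$ becomes isomorphic over $\Omega$ to an algebra
$k[z_{1},\ldots,z_{m}]/(z_{i}^{q_{i}})$ with $q_{i}>1$. Since $k$ is algebraically
closed, the two finite algebras are isomorphic over $k$.

We lift $z_{1},\ldots,z_{m}$ to $k[[T]]$, complete them to a system of coordinates
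by elements of $(\Phi)$, and put $q_{i}=1$ for $i>m$. This gives the equality of
ideals. The two minimal systems of generators differ by an invertible matrix,
which proves the last assertion.
\end{proof}

\subsection{Lifting of translations}
\label{sstrans}

\begin{defn}
A \textit{chart} of level $\lambda$ is a polynomial map $\gamma=\iota\circ\delta$,
where $\delta\in\dvr_{\bar{K}}[T]^{n}$ and $\delta(0)=0$, with the following two
properties. It maps $D^{n}$ isomorphically onto $Y^{\lambda}$, and the reduction
$\Phi$ of $\pi^{-\lambda}f\circ\gamma$ is a finite morphism
$\BA^{n}_{k}\rightarrow\BA^{n}_{k}$.
\end{defn}

We show that $\Phi$ is then an isogeny in suitable coordinates. Let $a>0$ be
rational and $M\subset\bar{K}$ a finite extension of $K$. We say that a
homomorphism of $\dvr_{K}$-algebras $g\colon\dvr_{M}\rightarrow\dvr/\pi^{a}\dvr$
is \textit{close to the inclusion} if it induces the canonical map
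$\dvr_{M}\rightarrow k$ and if, for a uniformizer $\varpi$ of $M$, the element
$g(\varpi)$ has a lift $\varpi'\in\varpi(1+\fm)$. Under the first condition, the
second does not depend on the choice of $\varpi$.

\begin{lem}
\label{lemext}
Let $M'\subset\bar{K}$ be a finite extension of $M$. Every
$g\colon\dvr_{M}\rightarrow\dvr/\pi^{a}\dvr$ close to the inclusion has an
extension to $\dvr_{M'}$ which is close to the inclusion.
\end{lem}

\begin{proof}
We may assume that $M'/M$ is normal. It is then a tower of an unramified
extension, a totally tamely ramified extension, and extensions of degree $p$.
Hence it suffices to treat the two cases below.

Suppose that the ramification index is $1$ and that the residue extension is
simple. Then $\dvr_{M'}=\dvr_{M}[\xi]$ for some $\xi$. Let $h$ be its minimal
polynomial and $h'\in\dvr[Z]$ a monic lift of $g(h)$. Since $\bar{h}'=\bar{h}$,
there is a root $\xi'$ of $h'$ congruent to $\xi$ modulo $\fm$. We send $\xi$ to
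$\xi'$.

Suppose that $M'/M$ is totally ramified. Let $\xi$ be a uniformizer of $M'$ and
$h=Z^{d}+\varpi\sum_{i<d}c_{i}Z^{i}$ its minimal polynomial. We put
$h'=Z^{d}+\varpi'\sum_{i<d}c'_{i}Z^{i}$, where $c'_{i}\in\dvr$ lifts $g(c_{i})$.
Both $\xi^{-d}h(\xi Z)$ and $\xi^{-d}h'(\xi Z)$ are integral and reduce to
$Z^{d}-1$. Hence $h'$ has a root $\xi'\in\xi(1+\fm)$, and we send $\xi$ to $\xi'$.
\end{proof}

\begin{prop}
\label{proptrans}
Let $\gamma$ be a chart of level $\lambda=(a,b)$ and $\Phi$ the reduction of
$\pi^{-\lambda}f\circ\gamma$. Then $\Phi\circ\alpha$ is an isogeny
$\Ga^{n}\rightarrow\Ga^{n}$ for some automorphism $\alpha$ of $\BA^{n}_{k}$ fixing
$0$.
\end{prop}

\begin{proof}
We verify the assumption of Lemma \ref{lemgroup}. Let $M$ be a finite extension of
$L$ containing $\pi^{a}$, $\pi^{b}$ and the coefficients of $\delta$, and let
$\varpi$ be a uniformizer of $M$. Since $Y^{\lambda}\subset W$, we have
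$\delta=\varpi\Delta$ with $\Delta\in\dvr_{M}[T]^{n}$. Define integers $d_{j}\ge1$
by $d_{j}v(\varpi)=\lambda_{j}$. Then $f_{j}\circ\gamma=\varpi^{d_{j}}E_{j}$ with
$E_{j}\in\dvr_{M}[T]$.

Let $c\in k^{n}$. Since $\Phi$ is surjective, there is $y\in Y^{\lambda}(C)$ such
that $\pi^{-\lambda}f(y)$ reduces to $c$. By sending $x_{i}$ to $y_{i}$, we obtain
a homomorphism $g\colon\dvr_{L}\rightarrow\dvr/\pi^{a}\dvr$. It is close to the
inclusion, because $y\in W$. We extend it to $\dvr_{M}$ by Lemma \ref{lemext}. Let
$\varpi'\in\varpi(1+\fm)$ lift $g(\varpi)$, and let $\Delta'$ and $E'_{j}$ be
polynomials over $\dvr$ lifting $g(\Delta)$ and $g(E_{j})$, with $\Delta'(0)=0$.
We define $\gamma'\colon D^{n}\rightarrow W$ by
\[
\gamma'=(y_{1}(1+\varpi'\Delta'_{1}),\,y_{2}+\varpi'\Delta'_{2},\ldots,
y_{n}+\varpi'\Delta'_{n}).
\]

For indeterminates $\Pi$ and $S_{1},\ldots,S_{n}$, there are identities
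\[
f_{j}(X_{1}(1+\Pi S_{1}),X_{2}+\Pi S_{2},\ldots,X_{n}+\Pi S_{n})
=f_{j}(X)+\Pi\, Q_{j}(X_{1}^{e}/\pi,X,\Pi,S).
\]
Here $Q_{j}$ is a polynomial over $\dvr_{K}$, which does not involve its first
argument if $j\ge 2$. Evaluating at $(x,\varpi,\Delta)$ and dividing by $\varpi$,
we obtain
\[
Q_{j}(u(x),x,\varpi,\Delta)=\varpi^{d_{j}-1}E_{j}
\]
in $\dvr_{M}[T]$. We apply $g$ to this equality. Since $b\le a$ and
$y_{1}^{e}/\pi\equiv u(y)\bmod\pi^{b}$, we get
\[
Q_{j}(y_{1}^{e}/\pi,y,\varpi',\Delta')\equiv(\varpi')^{d_{j}-1}E'_{j}
\mod \pi^{\lambda_{j}}
\]
for every $j$. Multiplying by $\varpi'$, we find
\[
f_{j}\circ\gamma'\equiv f_{j}(y)+(\varpi')^{d_{j}}E'_{j}
\mod \varpi\pi^{\lambda_{j}}.
\]
Since $\varpi'/\varpi\equiv 1$ and $E'_{j}\equiv E_{j}$ modulo $\fm$, the tuple
$\pi^{-\lambda}f\circ\gamma'$ is integral and reduces to $c+\Phi$. By
(\ref{eqxw}), the image of $\gamma'$ lies in $X^{\lambda}$. It is connected and
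contains $y$, so it lies in $Y^{\lambda}$. The reduction $\tau$ of
$\gamma^{-1}\circ\gamma'\colon D^{n}\rightarrow D^{n}$ satisfies
$\Phi\circ\tau=\Phi+c$.
\end{proof}

\subsection{Construction of charts}
\label{sschart}

We now move the level along a segment. Note that the levels form a convex set.

\begin{prop}
\label{propflow}
Let $w$ be a pair of positive rational numbers. Let $\lambda$ be a level admitting
a chart, or let $\lambda=(0,0)$ and $w=(1,1)$. Let $t_{*}>0$ be a rational number
such that $\lambda+t_{*}w$ is a level. Then there are rational numbers
$0=t_{0}<\cdots<t_{\ell}=t_{*}$ and, for $0\le l<\ell$, polynomial maps
$\gamma_{l}$ and weights $\omega^{(l)}$ with the following properties:
\begin{enumerate}
\item $\gamma_{l}=\gamma\circ\alpha$, where $\gamma$ is a chart of level
$\lambda+t_{l}w$ (or $\iota$, if this pair is zero) and
$\alpha\in\dvr_{\bar{K}}[T]^{n}$ fixes $0$ and has linear part in
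$\mathrm{GL}_{n}(\dvr)$.
\item The reduction of $P^{(l)}=\pi^{-\lambda-t_{l}w}f\circ\gamma_{l}$ is
$(\omega^{(l)},w)$-adapted, and $t_{l+1}-t_{l}\le\eps(P^{(l)})$. If $w=(1,1)$,
then the $q_{i}=1/\omega^{(l)}_{i}$ are powers of $p$ and this reduction generates
the ideal $(T_{1}^{q_{1}},\ldots,T_{n}^{q_{n}})$ of $k[[T]]$.
\item For every rational number $\eps$ with $0<\eps\le t_{l+1}-t_{l}$, the map
$\gamma_{l}(\pi^{\eps\omega^{(l)}}T)$ is a chart of level
$\lambda+(t_{l}+\eps)w$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $t_{l}<t_{*}$ and a map $\gamma$ as in (i) are given. Let
$\Phi^{(l)}$ be the reduction of $\pi^{-\lambda-t_{l}w}f\circ\gamma$. There are
formal coordinates in which $\Phi^{(l)}$ is $(\omega^{(l)},w)$-adapted for some
$\omega^{(l)}$. This follows from Lemma \ref{lemstart} if $\gamma=\iota$, and from
Proposition \ref{proptrans} and Lemma \ref{lemadapt} otherwise. Adaptedness, and
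the description of the ideal when $w=(1,1)$, are preserved if we truncate the
change of coordinates in a sufficiently high degree. We lift the truncation to
$\dvr_{\bar{K}}$ and correct it by Lemma \ref{lemopt}. This gives $\alpha$ such
that $P^{(l)}$ is optimal. We put $t_{l+1}=\min\{t_{*},t_{l}+\eps(P^{(l)})\}$, so
that (i) and (ii) hold.

We prove (iii). Put $\lambda'=\lambda+(t_{l}+\eps)w$. The component
$Y^{\lambda'}$ is contained in $\gamma(D^{n}_{-})$. We have seen this for
$\gamma=\iota$. If $\gamma$ is a chart, it holds because the reduction of
$\gamma^{-1}$ maps $Y^{\lambda'}$ to the finite set of zeros of $\Phi^{(l)}$. Now
$\alpha$ is an automorphism of $D^{n}_{-}$. By (\ref{eqxw}) and Lemma
\ref{lemstep} (ii), the map $\gamma_{l}(\pi^{\eps\omega^{(l)}}T)$ is an
isomorphism of $D^{n}$ onto $X^{\lambda'}\cap\gamma(D^{n}_{-})$. This set is thus
connected, and it is equal to $Y^{\lambda'}$. The reduction of
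$(P^{(l)})^{[\eps]}$ is finite by Lemma \ref{lemstep} (i). This proves (iii). We
continue with the chart obtained for $\eps=t_{l+1}-t_{l}$.

It remains to show that $t_{*}$ is reached. Suppose that it is not. Then
$t_{l+1}-t_{l}=\eps(P^{(l)})$ for every $l$. Put
$\mu_{l}=\dim k[[T]]/(\Phi^{(l)})$. The morphism $\Phi^{(l+1)}$ has degree
$\mu_{l}$, so that $\mu_{l+1}\le\mu_{l}$. For large $l$, we have
$\mu_{l+1}=\mu_{l}$, and $0$ is the only zero of $\Phi^{(l+1)}$. By Proposition
\ref{proptrans}, the morphism $\Phi^{(l+1)}$ is then an isogeny with infinitesimal
kernel in suitable coordinates. Hence $k[T]^{q}\subset k[\Phi^{(l+1)}]$ for a
power $q$ of $p$. Lemma \ref{lemopp} and the optimality of $P^{(l)}$ give
\[
\nu_{\omega^{(l+1)}}\ge\nu_{\omega^{(l)}},\qquad
\nu_{\omega^{(l+1)}}\neq\nu_{\omega^{(l)}}
\]
for all large $l$. But the $\omega^{(l)}$ range over a finite set, by Lemma
\ref{lemadapt} (i) and the inequality $\mu_{l}\le\mu_{0}$. This is a
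contradiction.
\end{proof}

\begin{thm}
\label{thmchart}
Let $L/K$ be a finite separable extension. Every level $\lambda$ admits a chart
$\gamma$ such that the reduction $\Phi$ of $\pi^{-\lambda}f\circ\gamma$ is an
isogeny $\Ga^{n}\rightarrow\Ga^{n}$. Its kernel $N^{\lambda}$ has order
$|\Sigma\cap Y^{\lambda}|$, and the reduction of $\gamma^{-1}$ maps
$\Sigma\cap Y^{\lambda}$ onto $N^{\lambda}(k)$.
\end{thm}

\begin{proof}
Let $\lambda=(a,b)$ and take a rational number $\eta$ with $0<\eta<b$. We apply
Proposition \ref{propflow} first to the segment from $(0,0)$ to $(\eta,\eta)$, and
then to the segment from $(\eta,\eta)$ to $(a,b)$. This gives a chart of level
$\lambda$. A lift fixing $0$ of the automorphism $\alpha$ in Proposition
\ref{proptrans} is an automorphism of $D^{n}$, so we may assume that $\Phi$ is an
isogeny. The remaining assertions follow from Lemma \ref{lemlocal}, applied at
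each zero of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpoly}]
Let $\lambda$ be $(r,r-1)$ or $(r,r)$. We write $G^{r}$ for the corresponding
group in (\ref{eqas}). Take $\gamma$ as in Theorem \ref{thmchart}, and let
$\mathrm{red}\colon Y^{\lambda}(C)\rightarrow k^{n}$ be the reduction of
$\gamma^{-1}$. By Proposition \ref{propflow} for $w=(1,1)$ and Lemma \ref{lemstep}
(ii), we have
\begin{equation}
\label{eqplus}
G^{r+}=\Sigma\cap\gamma(D^{n}_{-}).
\end{equation}
By Lemma \ref{lemlocal} and Lemma \ref{lemadapt} (ii), the identity component of
$N^{\lambda}$ is $\prod_{i}\alpha_{q_{i}}$ with $\prod_{i}q_{i}=|G^{r+}|$. Since
$k$ is algebraically closed, $N^{\lambda}$ is the product of this component and
$N^{\lambda}(k)$. It remains to show that the surjection
$G^{r}\rightarrow N^{\lambda}(k)$ is a homomorphism. Its kernel is then $G^{r+}$
by (\ref{eqplus}).

Let $\sigma\in G^{r}$. Since $\sigma(x)\in W$, the element $\sigma$ lies in the
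wild inertia group. We extend it to an element $\tilde{\sigma}$ of the wild
inertia subgroup of $\Aut(\bar{K}/K)$, and then to $C$ by continuity. We have
$\tilde{\sigma}(c)/c\in 1+\fm$ for every $c\in C^{\times}$. Let $\gamma'$ be
obtained by applying $\tilde{\sigma}$ to the coefficients of $\gamma$. It maps
$D^{n}$ to $X^{\lambda}$ and $0$ to $\sigma(x)$, so its image lies in
$Y^{\lambda}$. Moreover $\pi^{-\lambda}f\circ\gamma'$ reduces to $\Phi$. Hence the
reduction $\tau$ of $\gamma^{-1}\circ\gamma'$ satisfies $\Phi\circ\tau=\Phi$. The
morphism $\tau-\mathrm{id}$ takes values in the finite scheme $N^{\lambda}$, so it
is the constant $\mathrm{red}(\sigma(x))$. Since
$\tilde{\sigma}(\gamma(t))=\gamma'(\tilde{\sigma}(t))$ and $\tilde{\sigma}$ acts
trivially on $k$, we obtain
\[
\mathrm{red}(\tilde{\sigma}(y))=\mathrm{red}(y)+\mathrm{red}(\sigma(x))
\]
for $y\in Y^{\lambda}(C)$. We conclude by taking $y=\sigma'(x)$ for
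$\sigma'\in G^{r}$.
\end{proof}

The group schemes $N^{\lambda}$ are compatible with subextensions, as are the
upper ramification groups.

\begin{prop}
\label{propquot}
Let $L'$ be a subextension of $L/K$ and $\lambda$ a level. For suitable generators
of $\dvr_{L}$, there is a faithfully flat homomorphism from $N^{\lambda}$ to the
corresponding group scheme $N'^{\lambda}$ for $L'$.
\end{prop}

\begin{proof}
We mark the objects attached to $L'$ with a prime. Choose $x$ so that
$x_{i}=x'_{i}$ for $2\le i\le n'$ and $x_{n'+1}=x'_{1}/x_{1}^{e/e'}$. The map
$\rho(X)=(X_{1}^{e/e'}X_{n'+1},X_{2},\ldots,X_{n'})$ sends $x$ to $x'$, and
\[
f'_{1}\circ\rho-X_{n'+1}^{e'}f_{1}=X_{n'+1}^{e'}u-u'\circ\rho\in I.
\]
Hence $\rho$ maps $Y^{\lambda}$ to $Y'^{\lambda}$. We may take
$f_{j}=f'_{j}\circ\rho$ for $2\le j\le n'$, because their images in
$F_{K}[X_{2},\ldots,X_{n}]$ are part of a regular system of parameters. Let
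$\bar{\rho}$ be the reduction of $\rho$ in charts as in Theorem \ref{thmchart},
and put $\psi=(\bar{\rho},\Phi_{n'+1},\ldots,\Phi_{n})$. By (\ref{eqci}), the
function $\Phi'_{1}\circ\bar{\rho}$ is a linear combination of the $\Phi_{j}$ in
which $\Phi_{1}$ has a non-zero coefficient. Hence
$(\Phi'\times\mathrm{id})\circ\psi$ differs from $\Phi$ by a linear automorphism.
The morphism $\psi(s+t)-\psi(s)-\psi(t)$ thus takes values in a finite scheme, and
it vanishes. So $\psi$ is an isogeny, and
$N^{\lambda}=\psi^{-1}(N'^{\lambda}\times 0)$.
\end{proof}

\section{The formulas of Hilbert and Herbrand}
\label{sechh}

In this section, $L/K$ is Galois with group $G$, and we use only the levels
$(r,r)$. We apply Proposition \ref{propflow} with $\lambda=(0,0)$, $w=(1,1)$ and
$t_{*}$ so large that $G^{t_{*}}_{\log}=1$. We write $r_{l}$ for $t_{l}$, and we
keep the notation $\gamma_{l}$ and $P^{(l)}$. The equality (\ref{eqplus}) also
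holds for $r=0$ and $\gamma=\iota$, for the same reason.

\subsection{Orders in the algebra of functions on the Galois group}
\label{ssorder}

\begin{defn}
\label{defpl}
A family $\{A_{r}\}_{r\in\BQ_{\ge0}}$ of $\dvr$-submodules of $\Map(G,C)$ is
\textit{piecewise linear} if $\BQ_{\ge 0}$ is a finite union of closed intervals,
with rational or infinite endpoints, on each of which
$A_{r}=\bigoplus_{j}\dvr\pi^{-c_{j}r}h_{j}$ for a fixed basis $(h_{j})$ of
$\Map(G,C)$ and fixed rational numbers $c_{j}$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thmorder}]
The set where two piecewise linear families agree is defined, on each of finitely
many closed intervals, by finitely many non-strict linear inequalities with
rational coefficients. If two different such families start from $A_{0}$, there is
therefore a largest rational number $r$ such that they agree on $[0,r]$. They
cannot both satisfy $A_{r+\eps}=R_{\eps}(A_{r})$ for all small $\eps$. This proves
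the uniqueness.

For $r>0$, we define $A_{r}\subset\Map(G,\dvr)$ to be the algebra of restrictions
to $G=\Sigma$ of the power-bounded functions on $X^{(r,r)}$. The algebra $A_{0}$
is generated by the restrictions of $X_{1}/x_{1},X_{2},\ldots,X_{n}$. Indeed,
every $c\in L^{\times}$ is the product of a unit of $\dvr_{K}[x]$ and a power of
$x_{1}$, and a function with unit values is invertible in the finite
$\dvr$-algebra which it generates. Hence the family $\{A_{r}\}_{r\ge 0}$ is
increasing.

An element $\tilde{\sigma}\in\Aut(\bar{K}/K)$ with restriction $\sigma\in G$ acts
on $\Map(G,C)$ by $(\tilde{\sigma}h)(\tau)=\tilde{\sigma}(h(\sigma^{-1}\tau))$.
This action preserves each $A_{r}$ and commutes with $R_{\eps}$. The components of
$X^{(r,r)}$ meeting $\Sigma$ are conjugate to $Y^{(r,r)}$, so they are polydiscs,
and $A_{r}$ is finite over $\dvr$. Since $\dvr$ is henselian, $A_{r}$ is the
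product of its local factors. These are its restrictions to the classes of the
relation ``$h(\sigma)\equiv h(\tau)\bmod\fm$ for every $h\in A_{r}$'', and they
are permuted transitively by the action above. Let $\gamma$ be a chart of level
$(r,r)$, or $\iota$ if $r=0$. The class of $1$ is $\Sigma\cap\gamma(D^{n}_{-})$,
which proves (i) by (\ref{eqplus}). The corresponding factor $B_{r}$ is the
algebra of Lemma \ref{lemlocal} for $\pi^{-r}f\circ\gamma$. This proves (ii), by
Lemma \ref{lemadapt} (ii) and Lemma \ref{lemstart}.

For $r\ge t_{*}$, we have $B_{r}=\dvr$, so that $A_{r}=\Map(G,\dvr)$ and
$R_{\eps}(A_{r})=A_{r}$. Let $r\in[r_{l},r_{l+1}]$, and put
$Z=G^{r_{l}+}_{\log}$ and $q_{i}=1/\omega_{i}^{(l)}$. By Lemma \ref{lemstep} (ii),
the set $Z$ lies in $Y^{(r_{l+1},r_{l+1})}$. Let $T_{i}$ be the functions on $Z$
given by $\gamma_{l}^{-1}$. By Proposition \ref{propflow} and Lemma
\ref{lemlocal}, the direct factor $A_{r}|_{Z}$ of $A_{r}$ is generated by the
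functions
\[
S_{i}=\pi^{-(r-r_{l})/q_{i}}T_{i}.
\]
Modulo $\fm$, each $S_{i}^{q_{i}}$ is a combination of monomials of smaller
weight, and it is zero if $r<r_{l+1}$. This follows from Proposition
\ref{propflow} (ii) and Lemma \ref{lemstep} (i). By Nakayama's lemma and the
equality $|Z|=\prod_{i}q_{i}$, we have
\begin{equation}
\label{eqbasis}
A_{r}|_{Z}=\bigoplus_{0\le m_{i}<q_{i}}\dvr S^{m}.
\end{equation}
Together with the conjugates of (\ref{eqbasis}), this shows that the family is
piecewise linear. For $r_{l}\le r<r_{l+1}$, it also shows that
$B_{r}=A_{r}|_{Z}$ and that the $q_{i}(r)$ are the $q_{i}$, up to order.

Finally, let $r_{l}\le r<r_{l+1}$ and put $B=B_{r}$. Let $\eps>0$ be so small that
$r+\eps<r_{l+1}$, that $\eps\le v(p)$, and that $S_{i}^{q_{i}}\in\pi^{\eps}B$ for
every $i$. Since $R_{\eps}$ commutes with products, it suffices to show that
$R_{\eps}(B)$ is equal to
$B_{r+\eps}=B[\pi^{-\eps/q_{1}}S_{1},\ldots,\pi^{-\eps/q_{n}}S_{n}]$. The function
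$\pi^{-\eps/q_{i}}S_{i}$ belongs to $R_{\eps}(B)$, as we see by taking $q=q_{i}$.
Conversely, let
\[
h=\pi^{-\eps/q}\sum_{0\le m_{i}<q_{i}}c_{m}S^{m},\qquad c_{m}\in\dvr,
\]
satisfy $h^{q}\in B$. Then $\sum_{m}c_{m}^{q}S^{qm}=0$ in the
$\mathbf{F}_{p}$-algebra $B/\pi^{\eps}B=(\dvr/\pi^{\eps}\dvr)[S]/(S_{i}^{q_{i}})$.
For each $m$, we therefore have $v(c_{m})\ge\eps/q$, or $m_{i}/q_{i}\ge 1/q$ for
some $i$. In both cases $\pi^{-\eps/q}c_{m}S^{m}$ belongs to $B_{r+\eps}$.
\end{proof}

\begin{cor}
Let $L'/K$ be a Galois subextension of $L/K$, with invariants $q'_{i}(r)$. Then
$q'_{i}(r)\le q_{i}(r)$ for all $i$ and $r$, where both sequences are continued by
$1$.
\end{cor}

\begin{proof}
Since both sides are right continuous, we may assume that $r>0$. Let $N^{0}$ be
the identity component of $N^{(r,r)}$ and $\varphi$ the Frobenius of
$\Hom(N^{0},\Ga)$. For $c\ge 1$, the number of $i$ with $q_{i}(r)\ge p^{c}$ is the
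dimension of $\Ker\varphi\cap\mathrm{Im}\,\varphi^{c-1}$. By Proposition
\ref{propquot}, the module $\Hom(N^{0},\Ga)$ contains the corresponding module for
$L'$.
\end{proof}

\subsection{The different and the lower numbering}
\label{ssdiff}

We put $d_{\log}=v(\mathfrak{D}_{L/K})-1+1/e$.

\begin{proof}[Proof of Theorem \ref{thmhh}]
(i) Let $J(r)$ be the valuation of the Jacobian determinant at $0$ of
$\pi^{-r}f\circ\gamma$, where $\gamma$ is a chart of level $(r,r)$, or $\iota$ if
$r=0$. It does not depend on the chart, and it does not change if we compose
$\gamma$ with a map $\alpha$ as in Proposition \ref{propflow} (i). By
(\ref{eqci}), the ring $\dvr_{L}$ is the complete intersection defined by
$\pi f_{1},f_{2},\ldots,f_{n}$. Hence the Jacobian determinant of these
polynomials at $x$ generates the different (\cite[\S 10]{ku}). Since the Jacobian
determinant of $\iota$ is $x_{1}$, we have $J(0)=d_{\log}$. By Proposition
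\ref{propflow} (iii), we have
\[
J(r_{l+1})=J(r_{l})-(r_{l+1}-r_{l})\sum_{i=1}^{n}
\Bigl(1-\frac{1}{q_{i}(r_{l})}\Bigr).
\]
At the level $(t_{*},t_{*})$ the isogeny has trivial kernel, so that $J(t_{*})=0$.
We obtain the formula by summing over $l$.

(ii) For $r\ge0$, we put
\[
s_{r}(\sigma)=\min_{h\in A_{r}}v(h(\sigma)-h(1)).
\]
The minimum may be taken over any set of generators of the algebra $A_{r}$. Hence
$s_{0}(\sigma)$ is the left hand side of the formula. By Theorem \ref{thmorder}
(i), we have $s_{r}(\sigma)>0$ if and only if $r<r(\sigma)$. Suppose that
$\sigma\in G^{r_{l}+}_{\log}$. By (\ref{eqbasis}), we have
\[
s_{r}(\sigma)=\min_{q_{i}>1}\Bigl(v(T_{i}(\sigma))-\frac{r-r_{l}}{q_{i}}\Bigr)
\qquad (r_{l}\le r\le r_{l+1}).
\]
Thus $s_{r}(\sigma)$ is continuous and piecewise linear on $[0,r(\sigma)]$, and it
vanishes at $r(\sigma)$. For $r<r(\sigma)$, we define $q_{\sigma}(r)$ by the right
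derivative:
\begin{equation}
\label{eqqsigma}
\frac{d}{dr}s_{r}(\sigma)=-\frac{1}{q_{\sigma}(r)}.
\end{equation}
Then $q_{\sigma}(r)$ is one of the $q_{i}(r)>1$, and the formula follows by
integration.
\end{proof}

We compare the different with the orders of the ramification groups. Let
$\Omega^{1}_{\dvr_{L}/\dvr_{K}}(\log)$ be the module of relative logarithmic
differentials and $n_{0}$ its minimal number of generators. We have
$n_{0}\le 1+\dim\Omega^{1}_{F_{L}/F_{K}}\le 1+\log_{p}[F_{K}:F_{K}^{p}]$.

\begin{cor}
\label{corineq}
Assume that $L/K$ is wildly ramified.
\begin{enumerate}
\item The number of $i$ such that $q_{i}(r)>1$ is a non-increasing function of
$r$, equal to $n_{0}$ at $r=0$.
\item We have
\[
\int_{0}^{\infty}\Bigl(1-\frac{1}{|G^{r}_{\log}|}\Bigr)dr\le d_{\log}\le
\Bigl(1-\frac{1}{p}\Bigr)\int_{0}^{\infty}\log_{p}|G^{r}_{\log}|\,dr
\]
and
\[
d_{\log}\le n_{0}\int_{0}^{\infty}\bigl(1-|G^{r}_{\log}|^{-1/n_{0}}\bigr)dr.
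\]
\item The lower bound in (ii) is an equality if and only if $n_{0}=1$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) The number in question is the corank at $0$ of the Jacobian matrix of the
reduction of $\pi^{-r}f\circ\gamma$. The module
$\Omega^{1}_{\dvr_{L}/\dvr_{K}}(\log)$ is generated by
$d\log x_{1},dx_{2},\ldots,dx_{n}$ with the relations $df_{j}=0$. In other words,
it is presented by the Jacobian matrix of $f\circ\iota$ at $0$. This gives the
value at $r=0$. The number is constant on $[r_{l},r_{l+1})$. At $r_{l+1}$, the
reduction is obtained from $H=(a_{ji})(T_{i}^{q_{i}})$, where
$(a_{ji})\in\mathrm{GL}_{n}(k)$, by adding terms of weight less than $1$. These
terms involve no variable with $q_{i}=1$. Hence the columns of the Jacobian matrix
belonging to such variables remain linearly independent.

(ii), (iii) We have $\prod_{i}q_{i}(r)=|G^{r}_{\log}|$ except for finitely many
$r$. For powers $q_{i}\ge1$ of $p$, we have
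\[
1-\prod_{i}\frac{1}{q_{i}}\le\sum_{i}\Bigl(1-\frac{1}{q_{i}}\Bigr)\le
\Bigl(1-\frac{1}{p}\Bigr)\sum_{i}\log_{p}q_{i}.
\]
The first inequality is an equality if and only if at most one $q_{i}$ exceeds
$1$. The last bound in (ii) comes from the inequality of arithmetic and geometric
means for $1/q_{1}(r),\ldots,1/q_{n_{0}}(r)$. We conclude by (i) and Theorem
\ref{thmhh} (i).
\end{proof}

The lower bound in (ii) is the Swan conductor of the regular representation
divided by $|G|$. Thus Theorem \ref{thmhh} (i) gives the exact defect in the
conductor-discriminant formula. The first two bounds in (ii) have the shape of
Hyodo's inequalities for abelian extensions of higher local fields (\cite{hy}).

We end with an example showing that the $q_{i}(r)$ contain more information than
the filtration.

\begin{exa}
\label{exhidden}
Let $K=k_{0}(t_{1},t_{2})((\pi))$, where $k_{0}$ is algebraically closed of
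characteristic $p$. Take $c\in k_{0}-\mathbf{F}_{p}$ and integers $m$ and $m'$
with $0<m<m'<pm$. Let $L/K$ be the extension with group $(\BZ/p\BZ)^{2}$ defined
by
\[
z_{1}^{p}-z_{1}=\frac{t_{1}}{\pi^{pm'}},\qquad
z_{2}^{p}-z_{2}=\frac{c^{p}t_{1}}{\pi^{pm'}}+\frac{t_{2}}{\pi^{pm}}.
\]
The elements $x_{2}=\pi^{m'}z_{1}$ and $x_{3}=\pi^{m}(z_{2}-cz_{1})$ are integral
and reduce to $t_{1}^{1/p}$ and $t_{2}^{1/p}$. Hence $e=1$, and they generate
$\dvr_{L}$. With $x_{1}=\pi$, we have
\[
f\circ\iota=\bigl(T_{1},\ T_{2}^{p}-\pi^{(p-1)m'}T_{2},\
T_{3}^{p}-\pi^{(p-1)m}T_{3}-(c-c^{p})\pi^{pm-m'}T_{2}\bigr).
\]
For the weights $(1,1/p,1/p)$, the number $\eps(f\circ\iota)$ is
$\rho=p(pm-m')/(p-1)$. The reduction at this level is
$(T_{1},T_{2}^{p},T_{3}^{p}-(c-c^{p})T_{2})$, with kernel $\alpha_{p^{2}}$. For
every $\sigma\neq1$, we have $s_{0}(\sigma)=v(\sigma(x_{3})-x_{3})=m$. By Theorem
\ref{thmhh} (ii) and Corollary \ref{corineq} (i), all the $r(\sigma)$ are equal
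and satisfy $m=\rho/p+(r(\sigma)-\rho)/p^{2}$. Hence $r(\sigma)=pm'$, and
\[
(q_{1}(r),q_{2}(r))=
\begin{cases}
(p,p) & (0\le r<\rho),\\
(p^{2},1) & (\rho\le r<pm'),\\
(1,1) & (pm'\le r).
\end{cases}
\]
The filtration has the single jump $pm'$, independently of $m$. On the other hand,
Theorem \ref{thmhh} (i) gives
\[
v(\mathfrak{D}_{L/K})=2\rho\Bigl(1-\frac{1}{p}\Bigr)
+(pm'-\rho)\Bigl(1-\frac{1}{p^{2}}\Bigr)=(p-1)(m+m'),
\]
in agreement with the Jacobian determinant of $f\circ\iota$.
\end{exa}

\end{document}
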